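\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem*{CorB}{Corollary B.1}
\newtheorem*{CorC}{Corollary C.1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tM}{\widetilde M}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bA}{\mathbf A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

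\title[Polynomial mixing in nonpositive curvature]{Polynomial mixing of the Liouville measure on rank one manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed smooth rank one manifold of nonpositive curvature, of any dimension. We prove that its geodesic flow is polynomially mixing for the Liouville measure, with an exponent depending only on the dimension. Nothing is assumed about the singular set. We first show by a positive commutator estimate that bounded, almost invariant functions are weakly close to constants, with a power saving. This yields a local product structure with polynomial bounds, which lets us compare the flow with a random perturbation of itself. If the Jacobi operator vanishes along some geodesic, the rate of mixing is also bounded below by a power of time.
\end{abstract}

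\maketitle
\tableofcontents

\section{Introduction}

On a closed manifold of negative curvature, the geodesic flow is ergodic for the Liouville measure by the work of Hopf \cite{Ho} and Anosov \cite{An}. It is exponentially mixing by theorems of Dolgopyat \cite{Do} and Liverani \cite{Li}. A basic question, going back to Pesin \cite{Pe} and the survey \cite{BK}, is how much of this survives on rank one manifolds of nonpositive curvature.

Thermodynamic formalism gives an answer for many other invariant measures. Knieper \cite{Kn} proved that the measure of maximal entropy is unique. Burns, Climenhaga, Fisher and Thompson \cite{BCFT} proved uniqueness of the equilibrium state for H\"older potentials $F$ with the pressure gap $P(\Sing,F)<P(F)$, and Call and Thompson \cite{CT} obtained the Kolmogorov property. Under additional conditions, Wu \cite{Wu} built these states from Patterson--Sullivan measures and used their product structure to count closed geodesics. In all these works a gap makes the singular set negligible. The Liouville measure is an equilibrium state too, for the geometric potential, but here the gap fails already on every non-Anosov surface.

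The Liouville measure is ergodic on the regular set \cite{Pe,BB,Bu}. Whether the singular set is null remained open for decades, see \cite[Section 6.1]{BM}. Liu and Liu \cite{LL} proved it for real-analytic metrics, and under conditions on the set where the curvature vanishes. Lefeuvre \cite{Le} obtained microlocal regularity of invariant functions on surfaces. The surface case was then settled by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu, who also announce an extension to higher dimensions.

\begin{theorem}[{\cite[Theorem 1.1]{RRW}}]
The geodesic flow of a $C^{3+\Lip}$ metric of nonpositive curvature on a closed connected surface of negative Euler characteristic is ergodic for the Liouville measure.
\end{theorem}

These results contain no rate. Beyond the Anosov case, the only rates of mixing for the Liouville measure known to us are due to Lima, Matheus and Melbourne \cite{LMM1,LMM2}. They treat surfaces which are negatively curved except along a closed geodesic or on a flat cylinder, near which the metric has a prescribed form. In this paper we obtain a polynomial rate on every closed smooth rank one manifold.

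\subsection{Statement of main results}
Throughout, $M$ is a closed connected $C^\infty$ rank one Riemannian manifold of nonpositive sectional curvature and dimension $n\ge2$. We denote by $g^t$ the geodesic flow on $SM$, by $X$ its generator and by $m$ the Liouville probability measure. Observables are real valued, and $\|f\|_{\Lip}$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$.

\begin{thmm}\label{mixing}
There exist $\alpha=\alpha(n)>0$ and $C=C(M)$ such that for all Lipschitz functions $f_1,f_2$ on $SM$ and all $t\ge1$,
\[
\Big|\int f_1\cdot(f_2\circ g^t)\,dm-\int f_1\,dm\int f_2\,dm\Big|\le Ct^{-\alpha}\|f_1\|_{\Lip}\|f_2\|_{\Lip}.
\]
\end{thmm}

We do not use any earlier ergodicity result. The first half of the proof establishes the following quantitative form of ergodicity.

\begin{thmm}\label{invariant}
There exist $\beta=\beta(n)\in(0,1]$ and $C=C(M)$ such that for every measurable $u:SM\to[-1,1]$ with $Xu\in L^2(m)$ and every Lipschitz $f$,
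\[
\Big|\int uf\,dm-\int u\,dm\int f\,dm\Big|\le C\|Xu\|_{L^2}^{\beta}\|f\|_{\Lip}.
\]
\end{thmm}

\begin{CorB}
The measure $m$ is ergodic and $m(\Sing)=0$. For every Lipschitz $f$ and $T\ge1$,
\[
\Big\|\frac1T\int_0^Tf\circ g^t\,dt-\int f\,dm\Big\|_{L^2}^2\le CT^{-\beta}\|f\|_{\Lip}^2.
\]
\end{CorB}

The exponent $\alpha$ given by our proof is very small, and we do not determine the best one. However, a polynomial rate is all that holds in general. Let $\mathcal C(t)$ be the supremum of the left side in Theorem \ref{mixing} over $\|f_1\|_{\Lip},\|f_2\|_{\Lip}\le1$.

\begin{thmm}\label{lower}
Suppose that $R(\cdot,\dot c)\dot c\equiv0$ along some complete geodesic $c$. Then $\liminf_{t\to\infty}t^{4n}\,\mathcal C(t)>0$.
\end{thmm}

On a surface, such a geodesic exists exactly when the flow is not Anosov \cite{Eb}. Together with \cite{Do,Li} this gives a dichotomy.

\begin{CorC}
Let $n=2$. Either the geodesic flow is Anosov and $\mathcal C(t)$ decays exponentially, or $C^{-1}t^{-8}\le\mathcal C(t)\le Ct^{-\alpha}$ for all large $t$.
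\end{CorC}

We now describe the proofs and the sources of their ingredients. For Theorem \ref{invariant}, let $u_N$ be the part of $u$ with frequencies at most $N$. The chain of inequalities between Fourier modes of Guillemin and Kazhdan \cite{GK}, in the form given by Paternain, Salo and Uhlmann \cite{PSU}, reduces the theorem to the bound $\|\nabla u_N\|^2\le CN^{1-\gamma}$ for the horizontal gradient. On surfaces this chain was applied to the singular set in \cite{Le,RRW}.

We prove the gradient bound with an escape function on $T^*(SM)$, in the tradition of \cite{FS,Le}. It is built from the classical monotone quantity $\la J,J'\ra$ for Jacobi fields, and it is truncated by functional calculus after quantization. This gives the borderline bound with $\gamma=0$. The leading error is a second derivative of the curvature in the direction of a parallel Jacobi field. The second Bianchi identity shows that this derivative is small outside a set of small measure, and the power saving follows. This last step is related to the observation in \cite{LL} that zeros of the curvature of finite order are negligible.

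For Theorem \ref{mixing}, we insert an exponentially small random perturbation at regular intervals of time. Comparison with a random perturbation was used for intermittent maps by Liverani, Saussol and Vaienti \cite{LSV}. A finite time product structure shows that the perturbations hardly change correlations. Each of them can only decrease the $L^2$ norm, so one of them decreases it very little. At that moment a quantitative Hopf argument shows that the function is almost invariant, and Theorem \ref{invariant} applies. The Hopf argument uses the strict triangle inequality much as the cross ratio is used by Babillot \cite{Bab}.

Section 2 collects preliminaries. Theorem \ref{invariant} and its corollary are proved in Section 3. The product structure is constructed in Section 4, and Theorems \ref{mixing} and \ref{lower} are proved in Section 5. Two technical lemmas are proved in the Appendix.

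\section{Preliminaries}

We rescale the metric so that all sectional curvatures lie in $[-1,0]$. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on $M$ and on fixed auxiliary choices such as cutoff functions. For functions on $SM$, $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(m)$. We give $SM$ the Sasaki metric.

\subsection{Rank one manifolds}
Let $\tM$ be the universal cover, $\pi$ the footpoint projection, and $c_v$ the geodesic with initial velocity $v$. The Jacobi operator $K(v)=-R(\cdot,v)v$ acts on $v^\perp$ and satisfies $0\le K\le1$. Normal Jacobi fields solve $J''=KJ$. The closed invariant set $\Sing$ consists of those $v$ for which $c_v$ has a nonzero parallel normal Jacobi field. Its complement $\Reg$ is nonempty by the definition of rank one.

Let $\mathcal F$ be the compact manifold of orthonormal pairs $(v,Y)$ in $TM$, and put $\kappa(v,Y)=\la K(v)Y,Y\ra=\kappa(Y,v)\ge0$. Let $H$ be the vector field on $\mathcal F$ whose flow is parallel transport of the pair along $c_Y$. We often use that a smooth function $S\ge0$ satisfies $|dS|\lesssim\sqrt S$ on compact sets. This and $K^2\le K$ give
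\begin{equation}\label{sqrt}
|d\kappa|+|K(v)Y|+|K(Y)v|\lesssim\sqrt{\kappa(v,Y)}.
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemma}\label{flat}
There exists $k=k(n)\ge1$ such that for every small $\theta>0$ there is a smooth function $\chi_\theta:SM\to[0,1]$ with the following properties.
\begin{enumerate}
\item $\int\chi_\theta\,dm\lesssim\theta$, and $\|\chi_\theta\|_{C^j}\le C_j\theta^{-kj}$ for all $j$.
\item Suppose that $\chi_\theta(v)<1$, and that $\kappa\le\theta^k$ on the parallel translates of $(v,Y)$ along $c_v([-1,1])$. Then $|H^2\kappa(v,Y)|\le\theta$.
\end{enumerate}
\end{lemma}

\subsection{Geodesic spheres}
For $v\in S\tM$ and $t>0$, let $U_t(v)$ be the Hessian at $\pi v$ of the distance from $c_v(-t)$, restricted to $v^\perp$. Thus $J'(0)=U_t(v)J(0)$ for normal Jacobi fields with $J(-t)=0$. By comparison, $1/t\le U_t\le\coth t$.

For $t'\ge t$ we have $0\le U_t-U_{t'}\le1/t$. The upper bound follows by evaluating the index form on $[-t,0]$ at $(1+r/t)J(r)$, where $J(-t')=0$. Hence $U=\lim_{t\to\infty}U_t$ is continuous. For $t\ge1$ the map $U_t$ is $Ce^{Ct}$-Lipschitz. Comparing $U_t$ with $U_{\min\{t,t_0\}}$, where $t_0$ is a small multiple of $\log(1/\rho)$, we get in local trivializations
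\begin{equation}\label{modulus}
|U_t(v)-U_t(v')|\lesssim\frac1{\log(1/\rho)}\qquad\text{if }t\ge1\text{ and }d(v,v')\le\rho\le\tfrac12.
\end{equation}

Let $A_v(s)$ be the normal Jacobi tensor along $c_v$ with $A_v(0)=0$ and $A_v'(0)=I$. Put $\Theta(\pi v,c_v(s))=\det A_v(s)$ for $s>0$. This is the volume density in polar coordinates, and it is symmetric in its two arguments. The Jacobi field with initial data $(y,-U_s(-v)y)$ vanishes at time $s$. So every normal Jacobi field satisfies
\begin{equation}\label{jacobi}
J(s)=A_v(s)\big(J'(0)+U_s(-v)J(0)\big).
\end{equation}
Taking determinants gives, for $x_-=c_v(-t)$ and $x_+=c_v(s)$,
\begin{equation}\label{factor}
\Theta(x_-,x_+)=\Theta(x_-,\pi v)\,\Theta(\pi v,x_+)\det\big(U_t(v)+U_s(-v)\big).
\end{equation}

\subsection{Spherical harmonics}
Let $\mathcal H_l$ be the space of smooth functions on $SM$ which are spherical harmonics of degree $l$ on each fiber, and write $u=\sum_lu_l$ accordingly. Then $X=X_++X_-$ with $X_\pm:\mathcal H_l\to\mathcal H_{l\pm1}$.

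We denote by $\nabla u$ the full horizontal gradient, including the component $Xu$. Parallel transport acts isometrically between fibers, so $\|\nabla u\|^2=\sum_l\|\nabla u_l\|^2$. We need two consequences of the Pestov identity in nonpositive curvature.

\begin{lemma}[{\cite[Section 3 and Lemma 5.1]{PSU}}]\label{pestov}
For $u\in\mathcal H_l$ we have $\|\nabla u\|^2\lesssim(l+1)\|X_+u\|^2$. If $l\ge1$, then $\|X_-u\|\le(1+l^{-3})\|X_+u\|$.
\end{lemma}

The rank one hypothesis enters Theorem \ref{invariant} only through the next lemma, also proved in the Appendix.

\begin{lemma}\label{poincare}
Every $u\in C^\infty(SM)$ satisfies $\|u-\int u\,dm\|\lesssim\|\nabla u\|$.
\end{lemma}

\subsection{Semiclassical calculus}
Write $\la\xi\ra=(1+|\xi|^2)^{1/2}$. Let $S^j$ be the class of symbols on $T^*(SM)$ satisfying $|\partial_x^\mu\partial_\xi^\nu a|\le C_{\mu\nu}\la\xi\ra^{j-|\nu|}$ in charts, and let $\Psi^j$ be the corresponding semiclassical operators. Fix finitely many charts in which $m$ is Lebesgue measure, and real cutoffs supported in them with $\sum_i\chi_i^2=1$. Put
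\[
\Op(a)=\Op_h(a)=\sum_i\chi_i\,a^w(x,hD_x)\,\chi_i,
\]
using the Weyl quantization in each chart. Real symbols give symmetric operators. The Weyl symbol of an operator in $\Psi^j$ is invariant modulo $h^2S^{j-2}$ under volume preserving changes of coordinates. We use the following standard facts, see \cite[Chapters 4, 9 and 14]{Zw}, and \cite[Theorem 18.6.8]{Hor} for (P5). Let $\Phi^t$ be the cotangent lift of $g^t$, and let a dot denote the derivative along $\Phi^t$.

\begin{itemize}
\item[(P1)] Operators in $\Psi^0$ are bounded on $L^2$, and $\|\Op(a)\|\le\sup|a|+O(h^{1/2})$ for $a\in S^0$.
\item[(P2)] For $a\in S^j$ and $b\in S^l$, $\Op(a)\Op(b)-\Op(ab+\frac h{2i}\{a,b\})\in h^2\Psi^{j+l-2}$. Also $[\Psi^j,\Psi^l]\subset h\Psi^{j+l-1}$.
\item[(P3)] For $a\in S^j$, $[X,\Op(a)]-\Op(\dot a)\in h^2\Psi^{j-2}$.
\item[(P4)] For $a\in S^0$ and $|t|\le1$,
\[
\la\Op(a\circ\Phi^t)u,u\ra=\la\Op(a)(u\circ g^{-t}),u\circ g^{-t}\ra+O(h)\|u\|^2.
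\]
\item[(P5)] (Fefferman--Phong) If $a\in S^2$ and $a\ge0$, then $\Op(a)\ge-Ch^2$.
\end{itemize}
Each constant is bounded linearly by finitely many seminorms of each symbol involved. In (P5) the number of derivatives needed depends only on $n$.

\section{Almost invariant functions}

\subsection{An escape function}
A tangent vector to $SM$ at $v$ is a triple $(\tau,J,J')$, where $\tau$ is its component along $X$ and $J,J'\in v^\perp$ are its normal horizontal and vertical components. We write a covector as $\xi=(\xi_0,p,y)$, acting by
\[
\xi(\tau,J,J')=\xi_0\tau-\la p,J\ra+\la y,J'\ra.
\]
The Wronskian of two Jacobi fields is constant, so $\Phi^t$ is given by $\dot\xi_0=0$, $\dot y=p$, $\dot p=Ky$. Put
\[
Q=\la p,y\ra,\qquad E=\dot Q=|p|^2+\la Ky,y\ra\ge0.
\]
For a parameter $D\ge1$ define
\[
w=\la\xi\ra^{-1}\la\xi/D\ra^{-1},\qquad G=wQ,\qquad b=\dot G,\qquad q=D^{-1}\{G,\{G,b\}\}.
\]
Uniformly in $D$, the symbols $G$ and $b$ are bounded in $S^1$, while $G/D$ and $b/D$ are bounded in $S^0$. Hence $q$ is bounded in $S^0$.

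\begin{lemma}\label{escape}
We have $b+G^2/D\ge|p|^2\la\xi\ra^{-4}$.
\end{lemma}

\begin{proof}
Differentiation gives
\[
b=wE-wQ\big(Q+\la Ky,p\ra\big)\Big(\frac1{\la\xi\ra^2}+\frac1{D^2+|\xi|^2}\Big).
\]
Since $\la\xi\ra\le D\la\xi/D\ra$, we have $wQ^2/(D^2+|\xi|^2)\le G^2/D$. Moreover $Q^2\le|p|^2|y|^2$ and
\[
2|Q\la Ky,p\ra|\le|p|^4+|y|^2|Ky|^2\le|p|^4+|y|^2\la Ky,y\ra.
\]
Therefore
\[
b+\frac{G^2}D\ge\frac w{\la\xi\ra^2}\Big(\la\xi\ra^2E-|p|^2|y|^2-|p|^4-|y|^2\la Ky,y\ra\Big)\ge\frac{w|p|^2}{\la\xi\ra^2}.
\]
Finally, $w\ge\la\xi\ra^{-2}$.
\end{proof}

\subsection{The commutator estimate}
Call a symbol \emph{horizontal} if it is real, smooth, compactly supported, independent of $h$, and vanishes on $\{\xi_0=0,\ p=0\}$.

\begin{proposition}\label{commutator}
Let $a$ be a horizontal symbol. For small $h$, all $D\ge1$, and all smooth $u$ with $\|u\|\le1$ and $\|Xu\|\le1$,
\[
\|\Op(a)u\|^2\lesssim\|Xu\|+D^{-1}+h^2+h^3D+h^2D\|\Op(q)u\|.
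\]
In particular, taking $D=1/h$,
\begin{equation}\label{borderline}
\|\Op(a)u\|^2\lesssim\|Xu\|+h.
\end{equation}
\end{proposition}

\begin{proof}
Write $a=a_1+a_2\xi_0$, where $a_1,a_2$ are compactly supported and $a_1$ vanishes on $\{p=0\}$. Since $\|\Op(a_2\xi_0)u\|\lesssim h$, we may assume that $|a|\lesssim|p|$.

Put $\bA=\Op(a)$, $\bG=\Op(G)$, $\bB=\bB_0=[X,\bG]$ and $\bB_{j+1}=[\bG,\bB_j]$. For fixed $h$ and $D$ these operators are bounded, and $\bG$ is self-adjoint. Since $\bG\in\Psi^1$ and $\bB\in D\Psi^0$ uniformly, (P2) and (P3) give
\begin{equation}\label{B2}
\|\bB_2+h^2D\Op(q)\|+\|\bB_3\|\lesssim h^3D.
\end{equation}
Choose $r$ such that $a$ is supported in $\{|\xi|<r\}$. Fix a real $\varphi\in C_c^\infty(\RR)$ equal to $1$ on $[-2r,2r]$, and let $F(x)=\int_0^x\varphi^2$. This function is bounded and $X$ is skew-adjoint, so
\begin{equation}\label{flux}
|\la[X,F(\bG)]u,u\ra|\lesssim\|Xu\|.
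\end{equation}

\textbf{Step 1.} We compare $[X,F(\bG)]$ with $\varphi(\bG)\bB\varphi(\bG)$. Write $\varphi(x)=\int e^{isx}\hat\varphi(s)\,ds$ and $\bB(\tau)=e^{i\tau\bG}\bB e^{-i\tau\bG}$. With $s=s_1+s_2$, Duhamel's formula gives
\begin{align*}
[X,F(\bG)]&=\iint\hat\varphi(s_1)\hat\varphi(s_2)\,e^{is\bG/2}\Big(\int_{-1/2}^{1/2}\bB(s\tau)\,d\tau\Big)e^{is\bG/2}\,ds_1ds_2,\\
\varphi(\bG)\bB\varphi(\bG)&=\iint\hat\varphi(s_1)\hat\varphi(s_2)\,e^{is\bG/2}\,\bB\Big(\frac{s_1-s_2}2\Big)e^{is\bG/2}\,ds_1ds_2.
\end{align*}
Insert the expansion
\[
\bB(\tau)=\bB+i\tau\bB_1-\int_0^\tau(\tau-\tau')e^{i\tau'\bG}\bB_2e^{-i\tau'\bG}\,d\tau'.
\]
The terms with $\bB$ agree in the two formulas. The terms with $\bB_1$ vanish in each by symmetry. For the remainders we use $\|\bB_2e^{i\tau\bG}u\|\le\|\bB_2u\|+|\tau|\|\bB_3\|$ and the rapid decay of $\hat\varphi$. With \eqref{B2} and \eqref{flux} we obtain
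\begin{equation}\label{upperB}
\la\bB\varphi(\bG)u,\varphi(\bG)u\ra\lesssim\|Xu\|+h^3D+h^2D\|\Op(q)u\|.
\end{equation}

\textbf{Step 2.} By Lemma \ref{escape}, $b+G^2/D-ca^2\ge0$ for some $c>0$ independent of $D$. This symbol is bounded in $S^2$. By (P2), (P3) and (P5),
\[
\bB+D^{-1}\bG^2-c\bA^2\ge-Ch^2.
\]
Apply this to $\varphi(\bG)u$. Since $\|\bG\varphi(\bG)\|\lesssim1$, \eqref{upperB} shows that $\|\bA\varphi(\bG)u\|^2$ satisfies the bound in the proposition.

\textbf{Step 3.} It remains to remove $\varphi(\bG)$. Take a cutoff $0\le\chi\le1$ supported in $\{|\xi|<r\}$ with $\chi a=a$. The commutators of $\bG$ with $\bA$ and with $\Op(\chi)$ have norm $O(h)$. By the Fourier representation of $\varphi$, so do their commutators with $\varphi(\bG)$. Hence $z=(1-\varphi(\bG))\bA u$ satisfies $\|z-\Op(\chi)z\|\lesssim h$.

Let $\Pi$ be the spectral projection of $\bG$ for $\{|x|\ge2r\}$, so that $\Pi z=z$. As $|G|\le|\xi|/2$, we have $\|\bG\Op(\chi)\|\le r$ for small $h$. Thus
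\[
\|z\|\le\|\Pi\Op(\chi)z\|+Ch\le\frac1{2r}\|\bG\Op(\chi)z\|+Ch\le\frac12\|z\|+Ch.
\]
So $\|z\|\lesssim h$, and $\|\bA u\|\le\|\bA\varphi(\bG)u\|+Ch$.
\end{proof}

\subsection{A power saving for bounded functions}
We regard $\mathcal F$ as the set of covectors $(0,0,Y)$ with $|Y|=1$. Then $E=\kappa$ on $\mathcal F$. Write $H_f=\{f,\cdot\}$ for Hamiltonian vector fields.

\begin{lemma}\label{symbol}
The following estimates hold uniformly in $D$.
\begin{enumerate}
\item $|q(\xi)|\lesssim D^{-1}\la\xi\ra\la\xi/D\ra^{-3}$.
\item For $|\xi|\ge1$, $|q(\xi)|\lesssim\big(|Q|+\sqrt E+|H_Q^2E|\big)(\xi/|\xi|)$.
\item On $\mathcal F$, $H_Q^2E=H^2\kappa+O(\sqrt\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $Q$ and $E$ are quadratic in $\xi$, and $|\partial_x^\mu\partial_\xi^\nu w|\lesssim w\la\xi\ra^{-|\nu|}$. Hence $|Dq|\lesssim w^3\la\xi\ra^4$, which is (1).

Since $b=wE+Q\dot w$ and $H_G=wH_Q+QH_w$, we have
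\[
Dq=wH_Q\big(wH_Q(wE)\big)+O\big(|Q|w^3\la\xi\ra^2\big).
\]
Expand the first term. Then (2) follows from homogeneity, the bound $w^3\la\xi\ra^4\le D$, and $|H_QE|\lesssim\sqrt E$ on $\{|\xi|=1\}$.

For (3), fix $(v,Y)\in\mathcal F$. Extend $Y$ to a vector field on $M$, and let $Y^{\rm hor}$ be its horizontal lift to $SM$. Then $\xi(Y^{\rm hor})=\xi_0\la Y,v\ra-\la p,Y\ra$, so at the given point $dQ=-d(\xi(Y^{\rm hor}))$. There $-H_Q$ therefore equals the generator of the cotangent lift of the flow of $Y^{\rm hor}$. This lift moves $v$ and $y$ by parallel transport. For a vector field $Z$ on $M$, it changes $\xi(Z^{\rm hor})$ at the rate
\[
\xi([Y^{\rm hor},Z^{\rm hor}])=\pm\la R(Y,Z)v,Y\ra=\pm\la R(v,Y)Y,Z\ra,
\]
which is $O(\sqrt\kappa)$ by \eqref{sqrt}. So $H_Q=-H+O(\sqrt\kappa)$ on $\mathcal F$. For any smooth vector field $V$ we have $V^2E=\Hess E(V,V)+O(|dE|)$. Apply this to $H_Q$ and to an extension of $H$, and use $|dE|\lesssim\sqrt\kappa$.
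\end{proof}

\begin{proposition}\label{saving}
There exists $\gamma=\gamma(n)\in(0,\frac12]$ with the following property. For every horizontal symbol $a$, small $h$, and smooth $u$ with $|u|\le1$ and $\|Xu\|\le h^2$,
\[
\|\Op(a)u\|^2\lesssim h^{1+\gamma}.
\]
\end{proposition}

\begin{proof}
Let $D=h^{-1-\gamma}$ and $\theta=h^{4\gamma}$, with $\gamma$ small. Fix a real compactly supported cutoff $\chi$ equal to $1$ on $\bigcup_{|t|\le1}\Phi^t\{|\xi|\le1\}$, and put
\[
e_0=(\xi_0^2+|p|^2)\chi^2,\qquad e(\xi)=\int_{-1}^1e_0\big(\Phi^t(\theta\xi/D)\big)\,dt.
\]
The symbol $e$ is bounded in $S^0$, and $e_0$ is a finite sum of squares of horizontal symbols. Apply (P4) and \eqref{borderline} to $u\circ g^{-t}$, with semiclassical parameter $h\theta/D\le h$. This gives
\begin{equation}\label{esmall}
\la\Op(e)u,u\ra\lesssim h.
\end{equation}

Let $k$ and $\chi_\theta$ be as in Lemma \ref{flat}, and let $k'=12k+4$. We claim that
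\begin{equation}\label{pointwise}
q^2\le C\big(\theta+\chi_\theta+\theta^{-k'}e\big)\qquad\text{on }T^*(SM).
\end{equation}
Let $\xi$ be a covector at $v$. By Lemma \ref{symbol}(1) we may assume $\theta D\le|\xi|\le D/\theta$. Since $q$ is bounded, we may also assume $\chi_\theta(v)<1$ and $e(\xi)\le\theta^{k'}$. Write $\Phi^t(\xi/|\xi|)=(\xi_0,p(t),y(t))$. As $\theta^2\le|\theta\xi/D|\le1$,
\[
\int_{-1}^1\big(\xi_0^2+|p(t)|^2\big)\,dt\le\theta^{12k}.
\]
The function $p(t)$ is bounded in $C^2$. By interpolation, $|p|\lesssim\theta^{4k}$ and $|Ky|=|\dot p|\lesssim\theta^{2k}$ on $[-1,1]$. Put $Y=y(0)/|y(0)|$. Then $\xi/|\xi|$ is within $O(\theta^{2k})$ of $(0,0,Y)$. Since $\dot y=p$, also $y(t)$ is within $O(\theta^{2k})$ of the parallel translate of $Y$. Thus Lemma \ref{flat}(2) applies and gives $|H^2\kappa(v,Y)|\le\theta$. By Lemma \ref{symbol}(2) and (3), $|q(\xi)|\lesssim\theta$. This proves the claim.

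Apply (P5) to the difference of the two sides of \eqref{pointwise}. Its relevant seminorms are $O(\theta^{-k''})$ for some $k''=k''(n)\ge k'$. Since $|u|\le1$, we have $\la\chi_\theta u,u\ra\lesssim\theta$. With \eqref{esmall} we get
\[
\|\Op(q)u\|^2\lesssim\theta+\theta^{-k''}h.
\]
Choose $\gamma=1/(4k''+4)$. Then $\|\Op(q)u\|\lesssim h^{2\gamma}$, and every term in Proposition \ref{commutator} is $O(h^{1+\gamma})$.
\end{proof}

\subsection{Proof of Theorem \ref{invariant}}
By Friedrichs' mollification lemma we may assume that $u$ is smooth. Let $\|f\|_{\Lip}\le1$. It suffices to bound the left side by $Ch^{\gamma/4}$ whenever $h$ is small and $\|Xu\|\le h^2$. The theorem then holds with $\beta=\gamma/8$.

Let $\chi$ be a real compactly supported function of $|\xi|^2$ equal to $1$ near $\xi=0$, and put $\tilde u=\Op(\chi)u$. The symbol $\dot\chi$ is a multiple of $Q+\la Ky,p\ra$, so it is horizontal. So is $\xi(Z)\chi$ for every horizontal vector field $Z$. By Proposition \ref{saving},
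\[
\|X\tilde u\|\lesssim h^{(1+\gamma)/2},\qquad\|\nabla\tilde u\|\lesssim h^{(\gamma-1)/2}.
\]
We have $(X\tilde u)_{l+1}=X_+\tilde u_l+X_-\tilde u_{l+2}$. Hence Lemma \ref{pestov} gives
\[
\|X_+\tilde u_l\|\le\|(X\tilde u)_{l+1}\|+\big(1+(l+2)^{-3}\big)\|X_+\tilde u_{l+2}\|.
\]
Let $N=1/h$ and $l\le N$. Iterate this inequality up to a degree $l'\in[N,3N]$ of the same parity as $l$, and average over $l'$. Since $\|X_+\tilde u_{l'}\|\le\|\nabla\tilde u_{l'}\|$, the Cauchy--Schwarz inequality yields
\[
\|X_+\tilde u_l\|\lesssim N^{1/2}\|X\tilde u\|+N^{-1/2}\|\nabla\tilde u\|\lesssim h^{\gamma/2}.
\]
Put $l_0=h^{-\gamma/4}$. By Lemmas \ref{pestov} and \ref{poincare},
\[
\Big\|\sum_{l\le l_0}\tilde u_l-\int\tilde u\,dm\Big\|\lesssim l_0h^{\gamma/2}=h^{\gamma/4}.
\]
The vertical gradient of $f$ is bounded, so $\|\sum_{l>l_0}f_l\|\lesssim1/l_0$. Therefore $|\la\tilde u-\int\tilde u\,dm,f\ra|\lesssim h^{\gamma/4}$. Finally $\|\Op(1-\chi)f\|\lesssim h\|f\|_{H^1}$, so replacing $\tilde u$ by $u$ changes both $\la\tilde u,f\ra$ and $\la\tilde u,1\ra$ by $O(h)$. \qed

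\begin{proof}[Proof of Corollary B.1]
By Theorem \ref{invariant}, bounded invariant functions are constant. The invariant set $\Reg$ is open and nonempty, so it has full measure. Now let $\int f\,dm=0$ and $\|f\|_{\Lip}\le1$. Let $\mathsf A_T$ be the operator of averaging along the flow over $[0,T]$, and put $u=\mathsf A_T^*\mathsf A_Tf$. Then $|u|\le1$ and $|Xu|\le2/T$. Hence $\|\mathsf A_Tf\|^2=\la u,f\ra\lesssim T^{-\beta}$.
\end{proof}

\section{Local product structure}

\subsection{Uniformly regular vectors and bounded distortion}
If $U(v)$ has a kernel, then $c_v$ has a nonzero parallel normal Jacobi field on $(-\infty,0]$. For $v\in\Reg$ it follows that $U(g^tv)$ is positive definite when $t$ is large. By continuity of $U$, we can fix $r_0>0$ and a nonzero Lipschitz function $\omega\ge0$ on $SM$ such that
\begin{equation}\label{omega}
U(v')\ge\omega(v)I\qquad\text{whenever }d(v,v')\le r_0.
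\end{equation}
Put $\lambda=\frac14\int\omega\,dm$. Following the use of good orbit segments in \cite{BCFT,Wu}, define
\[
\Lambda_L=\Big\{v:\int_0^s\omega(g^{-r}v)\,dr\ge\lambda s\text{ for all }s\ge L\Big\}.
\]
We use the same notation for its lift to $S\tM$. If $v\notin\Lambda_L$, the integral is less than $2\lambda s$ for some $s=2^iL$. So Corollary B.1 and Chebyshev's inequality give
\begin{equation}\label{tail}
m(SM\setminus\Lambda_L)\lesssim L^{-\beta}.
\end{equation}

\begin{lemma}\label{spheres}
Fix a sufficiently small $r_1>0$. Let $L$ be large, $v\in\Lambda_L$, $t\ge2L$ and $x=c_v(-t)$. Let $\nu$ be the outer unit normal of the sphere $S(x,t)\subset\tM$. For $z,z'\in S(x,t)$ within distance $r_1$ of $\pi v$, we have
\begin{enumerate}
\item $U_t(\nu(z))\ge1/(2L)$;
\item $d(g^{-s}\nu(z),g^{-s}\nu(z'))\lesssim e^{-\lambda s}d(z,z')$ for $L\le s\le t$;
\item $|\log\Theta(x,z)-\log\Theta(x,z')|\lesssim L^3d(z,z')$.
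\end{enumerate}
\end{lemma}

\begin{proof}
The radial projection of the segment $[z,z']$ is a curve on the sphere of length $O(d(z,z'))$. Let $v'$ be the outer normal at a point of this curve. By convexity of the distance, $d(g^{-s}v',g^{-s}v)\le r_0$ for $0\le s\le t$ if $r_1$ is small.

Let $J$ be a normal Jacobi field along $c_{v'}$ with $J(-t)=0$ and $|J(0)|=1$. By \eqref{omega}, $|J|'(-s)\ge\omega(g^{-s}v)|J(-s)|$. Hence $|J(-s)|\le1$ for all $s\in[0,t]$, and $|J(-s)|\le e^{-\lambda s}$ for $s\in[L,t]$. The same bounds hold for $|J'(-s)|$ up to a constant. Integration along the curve gives (2). Since $|J|$ is convex, $|J|'(0)\ge(1-e^{-\lambda L})/L$, which gives (1).

For (3), consider the variation through geodesics from $x$ with variation field $J$. Use orthonormal frames which are parallel along each geodesic and vary at $x$ with speed $O(|J'(-t)|)$. The variation $\delta K$ of the matrix of the Jacobi operator satisfies
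\[
|\delta K(-s)|\lesssim|J(-s)|+|J'(-t)|+\int_s^t|J(-r)|\,dr.
\]
This is $O(L)$ for $s\le L$ and $O(e^{-\lambda s})$ for $s\ge L$. Variation of constants in the Jacobi equation, together with \eqref{jacobi}, gives
\[
\delta\log\Theta=\int_0^t\tr\Big(\big(U_{t-s}(g^{-s}v')+U_s(-g^{-s}v')\big)^{-1}\delta K(-s)\Big)\,ds.
\]
The inverse matrix has norm at most $s$, because $U_s\ge1/s$. So $|\delta\log\Theta|\lesssim L^3$.
\end{proof}

\subsection{The bracket map}
\begin{definition}
A \emph{$\rho$-perturbation} is a smooth $m$-preserving diffeomorphism $\psi$ of $SM$ such that $\psi$ and $\psi^{-1}$ are within $C^1$ distance $\rho$ of the identity.
\end{definition}

Let $\rho$ be small and $t,s\ge2$. Lift a $\rho$-perturbation $\psi$ to a map of $S\tM$ close to the identity. For $v\in S\tM$ put $x_-=c_v(-t)$. The convex function $r\mapsto d(x_-,c_{\psi v}(r))$ has positive derivative at $0$. So there is a unique $\sigma=\sigma(v)>-s$, depending smoothly on $v$, such that
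\[
x_+=c_{\psi v}(s+\sigma)\qquad\text{satisfies}\qquad d(x_-,x_+)=t+s.
\]
Let $\Upsilon v$ be the unit tangent vector of $[x_-,x_+]$ at distance $t$ from $x_-$. It joins the past of $v$ to the future of $\psi v$. Both $\Upsilon$ and $\sigma$ descend to smooth maps on $SM$. We write $\Jac\Upsilon$ for the absolute value of the Jacobian with respect to $m$.

\begin{proposition}\label{bracket}
Let $L$ be large, $\rho\le L^{-5}$ and $t,s\ge3L$. The following hold on $\Omega=\{v\in\Lambda_L:-\psi v\in\Lambda_L\}$.
\begin{enumerate}
\item $|\sigma|\lesssim\rho$. If $\pi\psi v=\pi v$, then $\angle(v,\psi v)^2\lesssim\sigma(v)\lesssim L\rho^2$.
\item $d(g^{-t}\Upsilon v,g^{-t}v)\lesssim e^{-\lambda t}$ and $d(g^s\Upsilon v,g^{s+\sigma}\psi v)\lesssim e^{-\lambda s}$.
\item $\Upsilon$ is injective on $\Omega$.
\item $\Jac\Upsilon\gtrsim L^{-n}$. If $L^2\le\log(1/\rho)$, then $|\Jac\Upsilon-1|\lesssim1/L$.
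\end{enumerate}
\end{proposition}

\begin{proof}
Let $v\in\Omega$, $v'=\psi v$ and $z=\pi\Upsilon v$. The triangle inequality gives $\sigma\ge-C\rho$.

\textbf{Step 1.} Let $\phi=d(\cdot,x_+)$ and $\Sigma=S(x_-,t)$, with outer normal $\nu$. At $\pi v$ we have $\operatorname{grad}\phi=-v+O(\rho)$. Hence $\la\operatorname{grad}\phi,\nu\ra\le-1/2$ within distance $r_1$ of $\pi v$, as $r_1$ is small. The Hessian of $\phi|_\Sigma$ is
\[
\Hess\phi|_{T\Sigma}-\la\operatorname{grad}\phi,\nu\ra U_t(\nu).
\]
In this region it lies between $1/(4L)$ and a constant, by Lemma \ref{spheres}(1). The gradient of $\phi|_\Sigma$ at $\pi v$ is $O(\rho)$. So $\phi|_\Sigma$ has a local minimum within distance $O(L\rho)$ of $\pi v$. At that point $\operatorname{grad}\phi=-\nu$, so the point is $z$. Thus
\[
d(v,\Upsilon v)\lesssim L\rho,\qquad\big|\operatorname{grad}(\phi|_\Sigma)(\pi v)\big|^2\lesssim\phi(\pi v)-\phi(z)\lesssim L\rho^2.
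\]
We have $\phi(z)=s$ and $\phi(\pi v')=s+\sigma$. If $\pi v'=\pi v$, the gradient above has norm $\sin\angle(v,v')$. This proves (1).

The vectors $v$ and $\Upsilon v$ are outer normals of $\Sigma$. The vectors $-v'$ and $-g^{-\sigma}\Upsilon v$ are outer normals of $S(x_+,s+\sigma)$, also at distance $O(L\rho)$ from each other. Lemma \ref{spheres}(2), applied to both spheres, proves (2).

\textbf{Step 2.} Suppose that $\Upsilon v_1=\Upsilon v_2$ with $v_1,v_2\in\Omega$. Choose lifts with the same image. They have the same points $x_-$ and $x_+$. Put $\ell=d(\pi v_1,\pi v_2)$, so that $d(v_1,v_2)\lesssim\ell\lesssim L\rho$, and define
\[
\mathcal Q(v_1,v_2)=\frac12\frac d{dr}\Big|_{r=0}d(c_{v_1}(r),c_{v_2}(r))^2.
\]
By Lemma \ref{spheres}(2), the two geodesics are within distance $\ell/2$ at time $-L$. By convexity, $\mathcal Q(v_1,v_2)\ge\ell^2/(2L)$. On the other hand, $\psi v_1$ and $\psi v_2$ are values of $-\operatorname{grad}\phi$. Since $\phi$ is convex, $\mathcal Q(\psi v_1,\psi v_2)\le0$.

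The function $\mathcal Q$ is smooth and vanishes to second order on the diagonal. As $\psi$ is $\rho$-close to the identity in $C^1$, these two values differ by $O(\rho\ell^2)$. Since $\rho\le L^{-5}$, this forces $\ell=0$ and proves (3).

\textbf{Step 3.} The map $g^{-t}\Upsilon g^t$ preserves each fiber of $SM$, so $\Jac\Upsilon$ is its Jacobian on the fiber over $x_-$. Vary the direction at $x_-$. The resulting variation of $v$ has Jacobi data $(y,U_t(v)y)$, and the map from the variation of the direction to $y$ has determinant $\Theta(x_-,\pi v)$. The normal Jacobi data of the variation of $v'$ are $(y,U_t(v)y)+O(\rho|y|)$. By \eqref{jacobi}, the component of the variation of $x_+$ normal to $c_{v'}$ is
\[
A_{v'}(s+\sigma)\big(U_t(v)+U_{s+\sigma}(-v')+O(\rho)\big)y.
\]
The point $x_+$ moves on $S(x_-,t+s)$, whose normal makes an angle $\vartheta=O(L\rho)$ with $c_{v'}$. Passing back from $x_+$ to its direction at $x_-$ divides volumes by $\Theta(x_-,x_+)$. Using \eqref{factor} for $\Upsilon v$, we find
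\[
\Jac\Upsilon(v)=\frac{\Theta(x_-,\pi v)\,\Theta(\pi v',x_+)}{\Theta(x_-,z)\,\Theta(z,x_+)\cos\vartheta}\cdot\frac{\det\big(U_t(v)+U_{s+\sigma}(-v')+O(\rho)\big)}{\det\big(U_t(\Upsilon v)+U_s(-\Upsilon v)\big)}.
\]
Replacing $z$ by $\pi g^{-\sigma}\Upsilon v$ changes $\log\Theta(z,x_+)$ by $O(\rho)$. So the first factor is $1+O(L^4\rho)$ by Lemma \ref{spheres}(3). Apart from the term $O(\rho)$, both matrices in the second factor lie between $1/(2L)$ and a constant. This gives $\Jac\Upsilon\gtrsim L^{-n}$.

By the Riccati equation, $U_s(-\Upsilon v)=U_{s+\sigma}(-g^{-\sigma}\Upsilon v)+O(\rho)$. Hence by \eqref{modulus} the two matrices differ by $O(1/\log(1/\rho))$. If $L^2\le\log(1/\rho)$, the ratio of their determinants is $1+O(1/L)$. This proves (4).
\end{proof}

\section{Decay of correlations}

In this section $N$ is a large parameter. Let $\mathcal A_N$ be the set of smooth functions $f$ on $SM$ with
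\[
\|f\|_\infty\le1,\qquad\|Xf\|_\infty+\|X^2f\|_\infty\le3,\qquad\|f\|_{C^2}\le e^{N^{3/2}}.
\]
Let $f_1,f_2\in\mathcal A_N$ and $t,s\ge N^2/2$, and put $w_1=f_1\circ g^{-t}$ and $w_2=f_2\circ g^s$. In the setting of Proposition \ref{bracket}, part (2) gives
\begin{equation}\label{leaves}
|w_1(\Upsilon v)-w_1(v)|+|w_2(\Upsilon v)-w_2(g^\sigma\psi v)|\lesssim e^{-N}\qquad(v\in\Omega).
\end{equation}
The same holds for $Xw_1$ and $Xw_2$.

\subsection{Two consequences of the product structure}
The first lemma says that a very small perturbation in the middle of a long orbit segment hardly changes correlations.

\begin{lemma}\label{insensitive}
For $w_1,w_2$ as above and every $e^{-N}$-perturbation $\psi$,
\[
|\la w_1,w_2\circ\psi\ra-\la w_1,w_2\ra|\lesssim N^{-\beta/2}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{bracket} with $\rho=e^{-N}$ and $L=N^{1/2}$. By \eqref{leaves} and the bound on $Xw_2$, on $\Omega$ we have
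\[
w_1\cdot(w_2\circ\psi)=(w_1w_2)\circ\Upsilon+O(e^{-N}).
\]
By \eqref{tail} and parts (3) and (4), both $\Omega$ and $\Upsilon\Omega$ have measure $1-O(L^{-\beta})$. A change of variables gives
\[
\la w_1,w_2\circ\psi\ra=\int_{\Upsilon\Omega}w_1w_2\,dm+O(L^{-\beta})=\la w_1,w_2\ra+O(L^{-\beta}).\qedhere
\]
\end{proof}

The second lemma is the Hopf argument. Put $\beta'=\beta/(4n+44)$.

\begin{lemma}\label{hopf}
If $\|w_1-w_2\|\le\eta$ and $\eta\ge1/N$, then $\|Xf_1\|\lesssim\eta^{\beta'}$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Put $L=\eta^{-1/(2n+22)}$, $\rho=L^{-5}$ and $\epsilon=L^2\rho^4+L^n\eta^{1/2}$. Then $\epsilon\lesssim\rho^2/L$. Integration by parts and the bound on $X^2$ give $\|Xw_1-Xw_2\|\lesssim\eta^{1/2}$.

Fix finitely many smooth fields $\Xi$ of skew-symmetric endomorphisms of $TM$ such that every $v\in SM$ satisfies $|\Xi v|\ge c$ for one of them, where $c>0$. We take them small enough that the fiberwise rotation $\psi=\exp(\rho\Xi)$ is a $\rho$-perturbation. For one such $\Xi$ let
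\[
\Omega'=\{v:|\Xi v|\ge c,\ \pm v\in\Lambda_L,\ \pm\psi v\in\Lambda_L\}.
\]
For $v\in\Omega'$, Proposition \ref{bracket} applies to $\psi$ at $v$ and to $\psi^{-1}$ at $\psi v$. Call the two time shifts $\sigma(v)$ and $\sigma'(v)$. By part (1),
\[
\rho^2\lesssim\sigma,\sigma'\lesssim L\rho^2.
\]
The key point is that both shifts are positive.

Write $\approx$ for equality up to an error of norm $O(\epsilon)$ in $L^1(\Omega')$. By parts (3) and (4), $\int_{\Omega'}|f\circ\Upsilon|\,dm\lesssim L^n\|f\|$ for every $f$. With \eqref{leaves} this gives
\[
w_1(v)\approx w_2(g^\sigma\psi v),\qquad Xw_1(v)\approx Xw_2(g^\sigma\psi v).
\]
Expand the right sides in $\sigma$, using $\sigma^2\lesssim\epsilon$. Then replace $w_2$ by $w_1$ at $\psi v$, which is allowed because $\psi$ preserves $m$. We obtain
\[
w_1(v)-w_1(\psi v)\approx\sigma\,Xw_1(\psi v)\approx\sigma\,Xw_1(v).
\]
The first of these two relations, for $\psi^{-1}$ at $\psi v$, reads
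\[
w_1(\psi v)-w_1(v)\approx\sigma'\,Xw_1(v).
\]
Adding them gives $(\sigma+\sigma')Xw_1\approx0$. Hence $\int_{\Omega'}|Xw_1|\,dm\lesssim\epsilon/\rho^2\lesssim1/L$.

By \eqref{tail}, the finitely many sets $\Omega'$ cover $SM$ up to measure $O(L^{-\beta})$. Since $|Xw_1|\le3$, we conclude that $\|Xf_1\|^2=\|Xw_1\|^2\lesssim L^{-\beta}=\eta^{2\beta'}$.
\end{proof}

\subsection{Proof of Theorem \ref{mixing}}
Write $T_ru=u\circ g^{-r}$.

\textbf{Step 1.} We construct a smoothing operator which almost commutes with $X$. Choose smooth divergence free vector fields $Z_1,\dots,Z_J$ which span every tangent space of $SM$. For $z\in\RR^J$, let $\psi_z$ be the composition of their flows for the times $z_1,\dots,z_J$. With $\rho=e^{-N}$, let
\[
P_1u=\int u\circ\psi_{\rho z}\;\zeta_1(z)\,dz,\qquad P_0=P_1P_1^*,
\]
where $\zeta_1$ is a fixed smooth probability density with small support around $0$. Then $P_0$ is an average of compositions with $\rho$-perturbations, and $0\le P_0\le1$ on $L^2$. The maps $z\mapsto\psi_z(v)$ are submersions near $0$. So derivatives in $v$ can be exchanged for derivatives in $z$ and integrated by parts, which gives $\|P_0u\|_{C^2}\lesssim\rho^{-2}\|u\|_\infty$.

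Fix a smooth probability density $\zeta$ supported in $(0,1)$, let $\zeta_N(r)=\zeta(r/N)/N$, and put
\[
P=\int\zeta_N(r)\,T_{-r}P_0T_r\,dr.
\]
This operator preserves integrals and does not increase $\|\cdot\|_\infty$. It satisfies $0\le P\le1$ on $L^2$ and $\|Pu\|_{C^2}\le e^{CN}\|u\|_\infty$. Integration by parts shows that $[X,P]$ and $[X,[X,P]]$ are given by the same formula, with $-\zeta_N'$ and $\zeta_N''$ in place of $\zeta_N$. Hence they have norm $O(1/N)$ on $L^\infty$.

\textbf{Step 2.} Let $f_1,f_2$ be smooth, with $C^2$ norms at most a small constant and $\int f_1\,dm=0$. For large $t$ put
\[
N=t^{1/3},\qquad\tau=N^2,\qquad k=\lfloor N^{\beta/4}\rfloor.
\]
Define $u_0=f_1$ and $u_{i+1}=PT_\tau u_i$ for $0\le i<k$. By Step 1, each iteration increases $\|Xu_i\|_\infty+\|X^2u_i\|_\infty$ by $O(1/N)$. So all $u_i$ lie in $\mathcal A_N$, and they have mean zero.

Let $I_i=\la T_{t-i\tau}u_i,f_2\ra$, so that $I_0$ is the correlation to be estimated. With $s=t-(i+1)\tau$,
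\[
I_i-I_{i+1}=\int\zeta_N(r)\,\big\la u_i\circ g^{-\tau-r},(1-P_0)(f_2\circ g^{s-r})\big\ra\,dr.
\]
Here $\tau+r$ and $s-r$ are at least $N^2/2$. By Lemma \ref{insensitive} each such difference is $O(N^{-\beta/2})$. Thus
\begin{equation}\label{telescope}
|I_0-I_i|\lesssim N^{-\beta/4}\qquad(0\le i\le k).
\end{equation}

\textbf{Step 3.} Since $0\le P\le1$, we have $\|u-Pu\|^2\le\|u\|^2-\|Pu\|^2$ for all $u$. Therefore
\[
\sum_{i<k}\|T_\tau u_i-u_{i+1}\|^2\le\|u_0\|^2\le1.
\]
Choose $i<k$ for which the summand is at most $1/k$. Then
\[
\|u_i\circ g^{-\tau/2}-u_{i+1}\circ g^{\tau/2}\|\le k^{-1/2},
\]
and Lemma \ref{hopf} gives $\|Xu_i\|\lesssim k^{-\beta'/2}$. The function $T_{t-i\tau}u_i$ satisfies the same bound, has mean zero, and is bounded by $1$. By Theorem \ref{invariant}, $|I_i|\lesssim k^{-\beta\beta'/2}$. Together with \eqref{telescope} this gives $|I_0|\lesssim t^{-\alpha_0}$, where $\alpha_0=\beta^2\beta'/24$.

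By homogeneity, the theorem holds for smooth functions, with exponent $\alpha_0$ and with $C^2$ norms on the right. A function with $\|f\|_{\Lip}\le1$ is uniformly within $O(\epsilon)$ of a smooth function of $C^2$ norm $O(1/\epsilon)$. Taking $\epsilon=t^{-\alpha_0/3}$ proves Theorem \ref{mixing} with $\alpha=\alpha_0/3$. \qed

\subsection{Proof of Theorem \ref{lower}}
Let $v_0=\dot c(0)$. The smooth function $\tr K\ge0$ vanishes on the orbit of $v_0$. Hence $|K(v)|\lesssim d(v,g^tv_0)^2$ for all $v$ and $t$.

Let $T$ be large and $r=\epsilon T^{-2}$, where $\epsilon>0$ is a small constant. We claim that $g^tB(v_0,r)\subset B(g^tv_0,1/T)$ for $0\le t\le T$. Indeed, as long as this inclusion holds, $|K|\lesssim T^{-2}$ along the orbits starting in $B(v_0,r)$. The Jacobi equation then gives $\|dg^t\|\le CT$ on that ball. So the image lies within distance $C\epsilon/T\le1/(2T)$ of $g^tv_0$, and the claim follows by continuity.

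Let $f_1(v)=\max\{r-d(v,v_0),0\}$, and fix a nonzero Lipschitz function $f_2\ge0$ with compact support in $\Reg$. Since $g^Tv_0\in\Sing$, we have $f_1\cdot(f_2\circ g^T)=0$ for large $T$. As $\dim SM=2n-1$,
\[
\mathcal C(T)\gtrsim\int f_1\,dm\int f_2\,dm\gtrsim r^{2n}\gtrsim T^{-4n}.
\]
This proves Theorem \ref{lower}. \qed

\section{Appendix: Proofs of two technical lemmas}

\begin{proof}[Proof of Lemma \ref{flat}]
We first record a sublevel estimate. For a fixed smooth function $S\ge0$ on $SM$ and small $\epsilon,\mu>0$ with $\epsilon\le\mu^3$,
\begin{equation}\label{sublevel}
m\{S\le\epsilon,\ |\Hess S|\ge\mu\}\lesssim\epsilon^{1/2}\mu^{-3/2}.
\end{equation}
Indeed, at a point of this set $|dS|\lesssim\sqrt\epsilon\ll\mu$. So on a coordinate ball of radius $c\mu$ around it, the second derivative of $S$ in some fixed direction has absolute value at least $c\mu$. In this ball, each line in that direction meets $\{S\le\epsilon\}$ in a set of length $O(\sqrt{\epsilon/\mu})$. Covering by such balls with bounded overlap gives \eqref{sublevel}.

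Put $k_0=8(n+2)$, $k=k_0^n$ and $\delta_i=\theta^{k_0^i}$ for $0\le i\le n$. Let $(v,Y)$ satisfy the hypothesis on $\kappa$ in (2). Since $\kappa\ge0$, Taylor's formula gives $H^2\kappa\ge-C\kappa^{1/3}\ge-\theta$ at $(v,Y)$. Call $v$ \emph{bad} if $H^2\kappa(v,Y)>\theta$ for some such $Y$. We will show that the $\theta^k$-neighborhood of the set of bad vectors has measure $O(\theta)$. Then any standard cutoff function supported in this neighborhood and equal to $1$ on the bad vectors serves as $\chi_\theta$.

Let $v$ be bad, with corresponding $Y$. The operator $K(v)$ has $n-1$ eigenvalues, so one of the $n$ intervals $(\delta_{i+1},\delta_i]$ contains none. Put $\delta=\delta_i$ and $s=\delta^{n+2}$, so that $\theta^k\le\delta_{i+1}=s^8$. Let $W$ be the span of the eigenvectors with eigenvalue greater than $\delta$, and let $j=\dim W$. Then $j\le n-2$, because $\kappa(v,Y)\le s^8$. Let $S$ be the elementary symmetric function of degree $j+1$ in the eigenvalues of $K$. It is smooth and nonnegative on $SM$, and
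\begin{equation}\label{Ssmall}
S(v)\lesssim s^8,\qquad|dS(v)|\lesssim s^4.
\end{equation}

Let $v_r$ be the parallel translate of $v$ along $c_Y$, and let $K_r$ be $K(v_r)$ written in a parallel frame. For a unit vector $Z\perp v$, the second Bianchi identity gives
\[
\la K_0'Y,Z\ra=-\la(\nabla_YR)(Z,v)v,Y\ra=\la(\nabla_ZR)(v,Y)v,Y\ra+\la(\nabla_vR)(v,Y)Y,Z\ra.
\]
The first term on the right is a derivative of $\kappa$, so it is $O(s^4)$ by \eqref{sqrt}. The second is the derivative at $0$ of $\la R(v,Y)Y,Z\ra$ under parallel transport along $c_v$. By \eqref{sqrt} this function is $O(s^4)$ on $[-1,1]$, and its second derivative is bounded. So its first derivative is $O(s^2)$. Thus $|K_0Y|\lesssim s^4$ and $|K_0'Y|\lesssim s^2$.

Since $\la K_0''Y,Y\ra=H^2\kappa(v,Y)>\delta$, Taylor's formula gives
\[
|K_sY|\lesssim s^2,\qquad\la K_sY,Y\ra\ge\frac{\delta s^2}3,\qquad\la K_sz,z\ra\ge\frac\delta2|z|^2\quad(z\in W).
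\]
For $\tau\in\RR$ and $z\in W$ it follows that
\[
\la K_s(\tau Y+z),\tau Y+z\ra\ge\frac{\delta s^2}3\tau^2+\frac\delta2|z|^2-Cs^2|\tau||z|\ge\frac{\delta s^2}4(\tau^2+|z|^2).
\]
In particular $Y\notin W$. By the min-max principle, the $j$ largest eigenvalues of $K_s$ are at least $\delta/2$, and the next one is at least $\delta s^2/8$. Hence $S(v_s)\gtrsim\delta^ns^2$. Comparing with \eqref{Ssmall} by Taylor's formula, we get
\[
|\Hess S(v)|\ge c\delta^n-Cs\ge2\delta^{n+1}.
\]
So the ball of radius $\theta^k$ about $v$ lies in $\{S\le Cs^8,\ |\Hess S|\ge\delta^{n+1}\}$. By \eqref{sublevel} this set has measure $O(\delta)$, and $\delta\le\theta$. There are fewer than $n^2$ such sets, one for each pair $(i,j)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poincare}]
Since $M$ has rank one, $\tM$ is neither a Riemannian product nor a symmetric space of rank at least two. By the theorems of de Rham and Berger--Simons \cite{Si}, its holonomy group is transitive on the unit sphere. So any two points of $SM$ are joined by a horizontal path.

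Let $Z_1,\dots,Z_J$ be the horizontal lifts of vector fields spanning $TM$, and let $\mathcal G$ be the group generated by their flows. By the orbit theorem \cite{Su}, the orbits of $\mathcal G$ are immersed submanifolds whose tangent spaces are spanned by the fields $\psi_*Z_i$ with $\psi\in\mathcal G$. A horizontal path stays in one orbit. Hence there is only one orbit, and these fields span $T(SM)$ at every point.

For $|r|\le1$, the flow of $Z_i$ satisfies $\|u\circ e^{rZ_i}-u\|\lesssim\|\nabla u\|$. By the triangle inequality and boundedness of Jacobians, the same holds for any composition of a bounded number of such maps. In particular it holds for the flow of each fixed field $\psi_*Z_i$.

Given $v_0\in SM$, choose $2n-1$ of these fields which form a basis at $v_0$. Let $\psi_z$ be the composition of their flows for the times $z_1,\dots,z_{2n-1}$. Then $\|u\circ\psi_z-u\|\lesssim\|\nabla u\|$ for $|z|\le1$. There is a neighborhood $O$ of $v_0$ such that, for every $v\in O$, the map $z\mapsto\psi_z(v)$ is a diffeomorphism from a fixed small ball onto a set containing $O$. Integration in $z$ gives
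\[
\iint_{O\times O}|u(v)-u(v')|^2\,dm(v)\,dm(v')\lesssim\|\nabla u\|^2.
\]
Finitely many such sets cover the connected space $SM$. Comparing the means of $u$ on overlapping sets proves the lemma.
\end{proof}

\end{document}
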